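# Single-source shortest $p$-disjoint paths in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suurballe and Tarjan showed how to find two arc-disjoint paths of minimum total cost from a source to every vertex of a digraph in near-linear time. They left the case of $p\ge3$ paths open. The best known bound, due to Bilò et al., is $O(p^2n^2+pn^2\log n)$. We give a randomized algorithm with running time $m^{1+o(1)}$ for every fixed $p$ and arbitrary nonnegative real costs. It also computes a preserver of optimal size, and an oracle for the cheapest disjoint paths from the source to any $p$ query vertices.

## 1. Introduction

Let $G$ be a loopless directed multigraph with $n$ vertices, $m\ge n$ arcs, nonnegative real costs $c$, and a source $s$. For $t\ne s$, let $\sigma(t)$ be the smaller of $p$ and the maximum number of arc-disjoint $s$–$t$ paths. We want, for every $t$, a family of $\sigma(t)$ arc-disjoint $s$–$t$ paths of minimum total cost. A *preserver* is a subgraph containing such a family for every $t$. It must have at least $\sum_t\sigma(t)$ arcs.

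### Previous results

Suurballe and Tarjan [1] solved the case $p=2$ in near-linear time, which is $O(m+n\log n)$ with Fibonacci heaps. They represent the paths implicitly. This is necessary, since the paths can have total length $\Omega(n^2)$.

For $p\ge3$, the best bound I know is that of Bilò, D'Angelo, Gualà, Leucci, Proietti and Rossi [2]. They compute all the paths, and a preserver with $\sum_t\sigma(t)$ arcs, in time $O(p^2n^2+pn^2\log n)$. Running an almost-linear minimum-cost flow algorithm [3] once per target also takes at least quadratic time. Zhou's recent near-linear algorithm for minimum-cost arborescence packing [4] minimizes the cost of the whole subgraph, so it does not give optimal paths to individual targets.

Even without costs, I know of no earlier subquadratic algorithm that computes all the numbers $\sigma(t)$ in general sparse digraphs when $p\ge5$. Network coding handles acyclic digraphs [5]. Algorithms for edge-connected components give linear time for $p=3$ [6] and time $O(m\sqrt n\log n)$ for $p=4$ [7].

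### The new result

A *request* is a multiset $S$ of at most $p$ vertices. A *solution* for $S$ is a family of arc-disjoint paths from $s$, one to each member of $S$. We write $t^i$ for the request consisting of $i$ copies of $t$.

**Theorem 1.** Fix $p$. There is a randomized algorithm that runs in time
$$m\cdot 2^{O(\sqrt{\log m})}=m^{1+o(1)}$$
and, with high probability, computes all of the following.

1. For every $t\neq s$, the number $\sigma(t)$ and the minimum cost of $i$ arc-disjoint $s$–$t$ paths for each $i\le\sigma(t)$.
2. A subgraph with exactly $\sum_t\sigma(t)$ arcs that contains an optimal solution for every feasible request. In particular, it is a preserver of optimal size.
3. An oracle that, given any request, returns its optimal cost or reports infeasibility in time $2^{O(\sqrt{\log m})}$. It lists an optimal solution within the same time per arc.

Alternatively, for every fixed $\varepsilon>0$, the running time can be made $O(m^{1+\varepsilon})$, with time $O(\log^2m)$ per cost query and $O(\log^3m)$ per listed arc.

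The model is a RAM with logarithmic word size in which costs are only added, subtracted and compared. Throughout, constants in $O(\cdot)$ may depend on $p$. The usual vertex-splitting reduction gives the same bounds for internally vertex-disjoint $s$–$t$ paths.

For fixed $p$, the running time is optimal up to the factor $m^{o(1)}$. It improves polynomially on [2] whenever $m\le n^{2-\Omega(1)}$; on denser graphs the bound of [2] is already almost linear. The algorithm of [2] is deterministic and polynomial in $p$. Ours is Monte Carlo, and its constants grow rapidly with $p$.

### Outline

We build oracles for $k=1,\dots,p$ targets in turn. If all but two targets are fixed, the residual graph has the tree structure used by Suurballe and Tarjan. Any vertex on the tree path between the two remaining targets then splits the request into two other requests (Section 2).

There are polynomially many such trees. The main step is to find one small set of *hubs* that cuts all of them into small pieces simultaneously (Section 3). A hierarchy of hub sets reduces every request to a few *local* requests. There are only $m^{1+o(1)}$ local requests, and one run of Dijkstra's algorithm solves them all (Section 4).

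## 2. Residual trees

An *$S$-flow* is a $0/1$ vector on the arcs whose net inflow at each $v\ne s$ is the multiplicity of $v$ in $S$. Copies of $s$ in $S$ have no effect. We write $S+v$ and $S-v$ for adding and removing one copy of $v$. Sums over multisets respect multiplicity, and $S\subseteq W$ means that every member of $S$ lies in the set $W$.

Call an instance *normal* if:

- every vertex has total degree at most $\Delta=O(1)$;
- every arc has positive cost;
- every request $S$ has a unique minimum-cost $S$-flow $F(S)$.

Costs may lie in any ordered abelian group. Section 5 reduces the problem to a normal instance with $N=O(m)$ vertices. Until then we work with a normal instance on a vertex set $V$ of size $N$, and write $\omega(S)$ for the cost of $F(S)$.

### 2.1 Shortest paths in residual graphs

A *dart* is an arc $e$ traversed forwards, at cost $c(e)$, or backwards, at cost $-c(e)$. A walk is a sequence of darts, and juxtaposition denotes concatenation. The residual graph $G_A$ contains the backward dart of each arc used by $F(A)$ and the forward dart of every other arc. By uniqueness of $F(A)$, every directed cycle of $G_A$ has positive cost.

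Let $|A|<p$. The vector $F(A+v)-F(A)$ decomposes into an $s$–$v$ path and cycles of $G_A$, and optimality excludes the cycles. Call the path $P_A(v)$. It is the unique shortest $s$–$v$ walk in $G_A$, and its cost is
$$d_A(v)=\omega(A+v)-\omega(A).$$
These paths form a spanning tree $T_A$ rooted at $s$. Let $T_A[a,v]$ be the path from $a$ to $v$ in this tree, where tree edges may be traversed in either direction. Identifying a path with its signed incidence vector, we have
$$F(A+v)-F(A+a)=T_A[a,v]. \tag{1}$$

The *reduced cost* of a walk $Z$ from $x$ to $y$ is $c_A(Z)=c(Z)+d_A(x)-d_A(y)$. It is zero on tree edges. By uniqueness of shortest walks, it is positive on all other darts of $G_A$. The graph $G_{A+a}$ arises from $G_A$ by reversing $P_A(a)$, that is, by re-rooting $T_A$ at $a$. This gives the following.

**Fact 2.** The graph $G_{A+a}$ contains all edges of $T_A$, directed away from $a$. These darts have $c_A=0$, and all its other darts have $c_A>0$.

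To *reduce* a walk means to delete repeatedly two consecutive darts that are reverses of each other. The next lemma is essentially the observation behind [1], applied to a residual graph.

**Lemma 3 (splitting).** Let $|B|\le p-2$, let $T=T_B$, and let $a,v\in V$.

(i) Reducing $P_{B+v}(a)\,T[a,v]$ gives $P_{B+a}(v)$.

(ii) For every vertex $x$ of $T[a,v]$, at least one of the following holds:

- (α) $P_{B+v}(a)=P_{B+v}(x)\,T[x,a]$;
- (β) $P_{B+a}(v)=P_{B+a}(x)\,T[x,v]$ and $P_{B+v}(a)=P_{B+x}(a)$.

*Proof.* Let $I=T[a,v]$. The graphs $G_{B+y}$ with $y\in I$ differ only in the directions of the edges of $I$. They therefore contain the same paths that start at $s$ and meet $I$ exactly in their last vertex. Let $Q$ be such a path with minimum $c_B(Q)$, and let $z$ be its last vertex. We claim that
$$P_{B+y}(y')=Q\,T[z,y']\qquad\text{whenever }y,y'\in I\text{ and }z\in T[y,y']. \tag{2}$$
By Fact 2, the right side is a path in $G_{B+y}$ of reduced cost $c_B(Q)$. Every $s$–$y'$ path in that graph has reduced cost at least $c_B(Q)$, because its prefix up to its first vertex on $I$ does. This proves (2).

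In particular, $P_{B+v}(a)=Q\,T[z,a]$ and $P_{B+a}(v)=Q\,T[z,v]$, which gives (i). If $z\in T[x,v]$, then (2) with $(y,y')=(v,x)$ gives (α). Otherwise $z\in T[a,x]$, and (2) with $(a,x)$ and with $(x,a)$ gives (β). ∎

### 2.2 Storing paths

We store each path and its reverse in persistent balanced trees [8]. Each node records the length, cost, end vertices and Karp–Rabin fingerprint [9] of its subpath. Concatenation, splitting and access by position take time $O(\log N)$. The longest common prefix of two paths is found by binary search in time $O(\log^2N)$. In the same time we can compare two paths lexicographically or reduce their concatenation.

Preprocessing and all possible queries together make only $N^{O(1)}$ fingerprint comparisons. With fingerprints of $O(\log N)$ bits, all of them are correct with high probability. We assume this from now on.

We also need the first or last internal vertex of a path that lies in a given set $R$. For this, each node keeps a bit saying whether its subpath meets $R$. The search then takes time $O(\log N)$. New nodes compute their bits from their children. Whenever a set is introduced or changed, we recompute its bit in all stored nodes. Only $O(\log N)$ sets will be in use at once, so these bits occupy $O(1)$ words per node.

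### 2.3 Oracles

A *$k$-oracle* returns a pointer to the stored path $P_A(v)$, for any $v$ and any $A$ with $|A|\le k-1$. With $O(1)$ oracle calls and path operations we can also do the following.

- **Find $T_A[a,v]$ for $|A|\le k-1$.** Reduce the reverse of $P_A(a)$ followed by $P_A(v)$.
- **Find $\omega(S)$ for $|S|\le k$.** The flow $F(S)$ is a sum of $|S|$ paths of the form $P_A(v)$.
- **Test whether $F(S)$ uses a given arc, for $|S|\le k$.** Use the same sum. A dart with head $y$ lies on $P_A(v)$ exactly when $P_A(y)$ ends with that dart and is a prefix of $P_A(v)$.

Fix an integer $K$ with $2^{\sqrt{\log_2N}}\le K\le N$, and put $\ell=\lceil\log_KN\rceil$. Call a quantity *small* if it is at most $K^{O(1)}$, with an exponent depending only on $p$. Both $\log N$ and $2^{O(\ell)}$ are small. Sections 3 and 4 prove the following.

**Theorem 4.** For a normal instance and each $k\le p$, a $k$-oracle with query time $2^{O(\ell)}\log^2N$ can be built in time $NK^{O(1)}$.

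## 3. Hubs

**Proposition 5.** Let $0\le q\le p-2$, and suppose we have a $(q+1)$-oracle as in Theorem 4. Given $U\subseteq V$ with $s\in U$, we can compute in time $NK^{O(1)}$ a set $R\subseteq V$ containing $s$, and a list $\Gamma(a)\subseteq W$ for each $a\in W:=U\cup R$, such that:

1. $|R-s|\le |U-s|/K$;
2. every list has small size;
3. if $B\subseteq W$, $|B|=q$, $a,v\in W$, and $T_B[a,v]$ has no internal vertex in $R$, then $v\in\Gamma(a)$.

The set $R$ need not lie inside $U$. So adding a hub can enlarge $W$ and create new trees $T_B$, which must be cut in turn. We will grow $R$ in rounds, and show that this process converges quickly.

### 3.1 Links and tails

The following definitions apply to any set $R\ni s$, with $W=U\cup R$ and $0\le j\le q$.

- A *$j$-context* is a multiset of $j$ vertices of $W$.
- A path is *clear* if it has no internal vertex in $R$.
- A *$j$-link of* $u\in V$ is a clear path $T_A[u,v]$, where $A$ is a $j$-context and $v\in W$. Its *end* is $v$. There are no $(-1)$-links.
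- For $u\ne s$ and a $j$-context $A$, let $\tau_A(u)$ be the suffix of $P_A(u)$ starting at the last vertex of $R$ strictly before $u$. This is a *$j$-tail of* $u$, and its first vertex is its *top*.

We count paths as sequences of darts, so a path arising from several contexts counts once. Define:

- $L_j$, the maximum number of $j$-links of a vertex of $V$, with $L_{-1}=0$;
- $\theta_j$, the maximum number of $j$-tails of a vertex of $V$;
- $\lambda_j$, the maximum over $r\in R$ of the number of $j$-tails that have top $r$ and last vertex in $W$.

It matters that the first two maxima range over all of $V$, since any vertex may later become a hub.

**Lemma 6 (contexts can be made local).** Let $u\ne s$ and let $A$ be a $j$-context. Either the reverse of $\tau_A(u)$ is a $(j-1)$-link of $u$, or $P_A(u)=P_{A^*}(u)$ for a $j$-context $A^*$ consisting of ends of $(j-1)$-links of $u$. Consequently $\theta_0=1$, and
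$$\theta_j\le L_{j-1}+L_{j-1}^{\,j}\qquad(j\ge1).$$

*Proof.* If every member of $A$ is the end of a $(j-1)$-link of $u$, take $A^*=A$. Otherwise choose $v\in A$ that is not, and put $B=A-v$. Then $T_B[u,v]$ is not clear. Let $x$ be its first internal vertex in $R$, so that $T_B[u,x]$ is a $(j-1)$-link of $u$.

Apply Lemma 3(ii) with $a=u$. In case (α), $\tau_A(u)=T_B[x,u]$, and we are done. In case (β), replacing $v$ by $x$ in $A$ leaves $P_A(u)$ unchanged, and we repeat. There are at most $j$ replacements. ∎

**Lemma 7.** A nonempty $j$-link $T_A[u,v]$ has one of three forms:

- it is $\tau_A(v)$;
- it is the reverse of $\tau_A(u)$;
- $\tau_A(u)$ and $\tau_A(v)$ have the same top, and the link is obtained by reducing the reverse of $\tau_A(u)$ followed by $\tau_A(v)$.

Consequently $L_j\le(1+\theta_j)(1+\lambda_j)$.

*Proof.* Let $z$ be the lowest common ancestor of $u$ and $v$ in $T_A$. If $z\in R$, then $z\in\{u,v\}$ because the link is clear. This gives one of the first two forms. If $z\notin R$, both tails begin with $\tau_A(z)$, which gives the third.

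For fixed $u$, the three forms allow at most $\lambda_j$, $\theta_j$ and $\theta_j\lambda_j$ links respectively. There is at most one empty link. ∎

These lemmas let us list the ends of links without examining all contexts. Put $\Gamma_{-1}(v)=\emptyset$ for $v\in W$. Given the lists $\Gamma_{j-1}$, form an undirected graph on $W$ by joining each $v$ to

- every member of $\Gamma_{j-1}(v)$, and
- if $v\ne s$, the top of $\tau_A(v)$ for every $j$-context $A\subseteq\Gamma_{j-1}(v)$.

Let $\Gamma_j(v)$ be the set of vertices within distance two of $v$ in this graph. Then $v\in\Gamma_j(v)$, and the relation $u\in\Gamma_j(v)$ is symmetric. Put $g_j=\max_v|\Gamma_j(v)|$.

**Lemma 8.** For $v\in W$, the list $\Gamma_j(v)$ contains the end of every $j$-link of $v$. Moreover,
$$g_j\le(1+g_{j-1}+\theta_j+\lambda_j)^2.$$

*Proof.* We use induction on $j$. By Lemma 6 and the induction hypothesis, each vertex of $W$ is adjacent to the tops of all its $j$-tails. By Lemma 7, the end of each $j$-link of $v$ is then within distance two of $v$. The graph has maximum degree at most $g_{j-1}+\theta_j+\lambda_j$, which gives the bound. ∎

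If $g_0,\dots,g_j$ are small, these lists can be computed in time $NK^{O(1)}$.

### 3.2 Cutting a family of paths

Let $\mathcal Y$ be a set of paths. Its *trie* is the forest whose nodes are the prefixes of members of $\mathcal Y$, with one root for each starting vertex. The *label* of a node is its last vertex. Every node has at most $\Delta$ children. We use a standard bottom-up tree partition, in the style of [10].

**Lemma 9.** For any integer $M\ge1$, we can mark at most $|\mathcal Y|/M$ trie nodes so that the following holds for every node $\nu$. At most $\Delta M$ members of $\mathcal Y$ lie strictly below $\nu$ with no marked node strictly in between. The time is $|\mathcal Y|\log^{O(1)}(N+|\mathcal Y|)$.

*Proof.* Process the trie from the leaves upwards. The weight of a node is the sum of the values passed up by its children, plus one if the node belongs to $\mathcal Y$. If the weight exceeds $M$, mark the node and pass up $1$. Otherwise pass up the weight. Each mark destroys at least $M$ units of weight, so there are at most $|\mathcal Y|/M$ marks.

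The value passed up by a node $\nu'$ is at most $M$. By induction, it is at least the number of members $y$ at or below $\nu'$ such that no node from $\nu'$ inclusive to $y$ exclusive is marked. Summing over the children of $\nu$ proves the stated property.

Only members of $\mathcal Y$ and branching nodes can be marked. We can therefore work on the compressed trie, which is built by sorting $\mathcal Y$ and finding the longest common prefixes of consecutive members. ∎

### 3.3 The construction

Start with $R=\{s\}$. For each $j\in\{0,\dots,q\}$, maintain a set of *$j$-pending* vertices, initially $U-s$. While some vertex is pending, take the least $j$ that has a $j$-pending vertex and perform the following *$j$-round*. Let $h$ be the number of $j$-pending vertices.

1. Compute the lists $\Gamma_{j-1}$ for the current $R$.
2. Let $\mathcal Y$ be the set of tails $\tau_A(v)$ such that $v\in W-s$, $A\subseteq\Gamma_{j-1}(v)$ is a $j$-context, and $A+v$ contains a $j$-pending vertex.
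3. Apply Lemma 9 to $\mathcal Y$ with $M=\lceil 2pK|\mathcal Y|/h\rceil$.
4. Empty the set of $j$-pending vertices. Then add the labels of all marked nodes to $R$. Each vertex that thereby joins $W$ becomes $i$-pending for every $i\in\{0,\dots,q\}$.

The set $\mathcal Y$ is nonempty, since we may take $v$ pending and $A=v^j$. When no vertex is pending, output $R$ and the lists $\Gamma=\Gamma_q$. Property 3 of Proposition 5 holds by Lemma 8.

**Lemma 10.** The construction ends after at most $(\ell+1)^{q+1}$ rounds, and $|R-s|\le|U-s|/K$.

*Proof.* A round that processes $h$ pending vertices adds at most $h/(2pK)$ vertices to $R$. Each vertex of $W-s$ is processed at most once for each $j$, hence at most $p$ times. So the construction ends, and
$$|R-s|\le\frac{|W-s|}{2K}\le\frac{|U-s|+|R-s|}{2K}.$$
This gives the size bound.

Consider two $j$-rounds with only rounds of lower index between them, and suppose they process $h$ and $h'$ vertices. When the first begins, nothing is pending at a lower index. The rounds in between therefore process only the $h'$ vertices that have joined $W$ since then, each at most $j$ times. Thus
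$$h'\le \frac{h+jh'}{2pK},$$
and so $h'\le h/K$. Since $h<N\le K^\ell$, at most $\ell$ rounds of index $j$ occur without an intervening round of higher index.

If $r_j$ is the number of rounds of index at least $j$, it follows that $r_j+1\le(\ell+1)(r_{j+1}+1)$. As $r_{q+1}=0$, this proves the bound on the number of rounds. ∎

**Lemma 11.** At any moment between rounds when no vertex is $i$-pending for any $i\le j$, the numbers $L_j,\theta_j,\lambda_j,g_j$ are small.

*Proof.* We use induction on $j$, starting from $L_{-1}=g_{-1}=0$. The induction hypothesis applies at the moment in question. It also applies at the start of every $j$-round. At all these times $L_{j-1}$ and $g_{j-1}$ are small, and so is $\theta_j$ by Lemma 6.

In a $j$-round, the vertex $v$ in step 2 is pending or lies in the list of a pending vertex, by symmetry of the lists. Hence $|\mathcal Y|\le h(1+g_{j-1})^{j+1}$. So the threshold $M$ is small in every $j$-round.

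By Lemmas 7 and 8, it remains to show that $\lambda_j$ is small. Fix $r\in R$, and let $\tau$ be a current $j$-tail with top $r$ and last vertex $v\in W$. At most $L_{j-1}$ such paths are $(j-1)$-links of $r$. Assume that $\tau$ is not one of them.

*Step 1: $\tau$ is a suffix of a path that was cut in some $j$-round.* Consider the current $j$-contexts $A$ for which $\tau$ is a suffix of $P_A(v)$. Since nothing is $j$-pending, each of them satisfied $A+v\subseteq W$ at the start of some past $j$-round. Choose $A$ and such a round so that the round is as early as possible.

Let $R'\subseteq R$ and $W'\subseteq W$ be the sets at the start of this round. Let $\tau'$ be the tail of $v$ in context $A$ with respect to $R'$. Since $R'\subseteq R$, the path $\tau$ is a suffix of $\tau'$.

Apply Lemma 6 with respect to $R'$. In its first case, $\tau'$ is a path of $T_B$ for some $B\subseteq W'$ of size $j-1$. Then $\tau=T_B[r,v]$ is a current $(j-1)$-link of $r$, contrary to our assumption.

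So the second case holds. By Lemma 8, $P_A(v)=P_{A^*}(v)$ for a $j$-context $A^*$ inside that round's list $\Gamma_{j-1}(v)$. The multiset $A^*+v$ contained a $j$-pending vertex. Indeed, in the first $j$-round $v$ itself is pending, and in a later one $A^*+v$ would otherwise have been inside $W$ at the start of the previous $j$-round, contradicting our choice. Hence $\tau'$ belongs to that round's set $\mathcal Y$.

*Step 2: each $j$-round accounts for a small number of paths $\tau$.* Write $\tau'=\nu\tau$. Then $\nu$ is a trie node with label $r$. It is either the root with label $r$, or a $j$-tail of $r$ with respect to $R'$. Since $\theta_j$ was small at the start of the round, the number of choices for $\nu$ is small.

The trie nodes strictly between $\nu$ and $\tau'$ are labelled by internal vertices of $\tau$. These vertices are not in $R$, so none of those nodes was marked. By Lemma 9, each $\nu$ allows at most $\Delta M$ choices of $\tau'$, and hence of $\tau$.

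The number of rounds is small by Lemma 10. Therefore $\lambda_j$ is small. ∎

*Proof of Proposition 5.* Properties 1, 2 and 3 follow from Lemmas 10, 11 and 8 respectively. At the start of a $j$-round, $g_0,\dots,g_{j-1}$ are small by Lemma 11. The round therefore uses $NK^{O(1)}$ oracle calls and path operations.

The number of rounds is small, so at most $NK^{O(1)}$ nodes of stored paths ever exist. Recomputing their bits for $R$ after each round also fits within time $NK^{O(1)}$. ∎

## 4. Building the oracles

We prove Theorem 4 by induction on $k$. For $k=1$, run Dijkstra's algorithm and obtain each path by appending one dart to the path of its parent. Now let $2\le k\le p$, and assume we have a $(k-1)$-oracle.

### 4.1 States and moves

A *state* is a multiset $C$ of exactly $k$ vertices. It is *solved* once we have stored $P_{C-b}(b)$ for every $b\in C$. We then also know $\omega(C)$. A state is *trivial* if it contains $s$. The $(k-1)$-oracle solves trivial states.

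A *move* from $C'=A+x$ to $C=A+a$ is a nonempty path $Z$ from $x$ to $a$ in $G_A$. Since $P_A(x)Z$ is an $s$–$a$ walk in $G_A$,
$$\omega(C)\le\omega(C')+c(Z). \tag{3}$$
The move is *tight* if equality holds, or equivalently if $P_A(a)=P_A(x)Z$.

Given a tight move from a solved state to $C$, we can solve $C$ with $O(1)$ path operations and calls to the $(k-1)$-oracle. Concatenation gives $P_{C-a}(a)$, and Lemma 3(i) gives the other paths.

We use two *rules*. Each is a set of $O(1)$ moves into a nontrivial state $C$, at least one of which is tight. Both can be generated with the $(k-1)$-oracle, by Section 2.3.

- **Step rule.** Write $C=A+a$, and take one move for each dart of $G_A$ entering $a$. The last dart of $P_A(a)$ gives a tight move.
- **Split rule.** Write $C=B+a+v$, and let $x$ be an internal vertex of $T_B[a,v]$. Take the move $T_B[x,a]$ from $B+v+x$ and the move $T_B[x,v]$ from $B+a+x$. These are moves by Fact 2, and one of them is tight by Lemma 3(ii).

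A move can have negative cost, so we introduce a potential. Put
$$\psi(C)=\sum_{b\in C}\omega(C-b),\qquad \Phi(C)=(k-1)\,\omega(C)-\psi(C).$$
Define the *length* of a move $Z$ from $C'$ to $C$ to be
$$(k-1)\,c(Z)+\psi(C')-\psi(C).$$
The $(k-1)$-oracle computes $\psi$, and hence lengths. By (3), the length is at least $\Phi(C)-\Phi(C')$, with equality exactly for tight moves.

**Lemma 12.** Every move has nonnegative length, and there is no directed cycle of tight moves.

*Proof.* For a move $Z$ from $A+x$ to $A+a$,
$$\psi(A+x)-\psi(A+a)=\sum_{b\in A}\bigl(d_{A-b}(x)-d_{A-b}(a)\bigr).$$
Its length is therefore $\sum_{b\in A}c_{A-b}(Z)$. Each term is nonnegative by Fact 2, because $Z$ lies in $G_{(A-b)+b}$.

On a cycle of tight moves the lengths sum to zero, so they are all zero. It thus suffices to show that every move of length zero strictly increases
$$\mu(C)=\sum_{\{b,b'\}}\bigl\|F(C-b)-F(C-b')\bigr\|_1,$$
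where the sum ranges over the $\binom k2$ pairs of members of $C$.

Suppose $Z$ has length zero. By Fact 2, for every $b\in A$, the path $Z$ lies in $T_{A-b}$ and is directed away from $b$. By (1),
$$F(A-b+a)=F(A-b+x)+Z\qquad\text{for every }b\in A.$$
So the terms of $\mu$ for pairs inside $A$ do not change.

The term that pairs the moving member with $b\in A$ changes, by (1), from the number of darts of $T_{A-b}[b,x]$ to that of $T_{A-b}[b,a]$. It increases by the number of darts of $Z$. Since $A$ is nonempty, $\mu$ strictly increases. ∎

### 4.2 Reduction to local states

Put $U_0=V$. For $i=0,\dots,\ell-1$, apply Proposition 5 to $U_i$ with $q=k-2$. Call the resulting hub set $U_{i+1}$ and the lists $\Gamma^{(i)}$, and put $W_i=U_i\cup U_{i+1}$. Since $|U_\ell-s|\le(N-1)/K^\ell<1$, we have $U_\ell=\{s\}$. Over all $k$, this creates at most $p\ell=O(\log N)$ hub sets, as promised in Section 2.2.

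Call a state *local* if it is contained in $\Gamma^{(i)}(a)$ for some $i$ and some $a\in W_i$. There are $NK^{O(1)}$ local states.

**Lemma 13.** For every state $C$ we can construct a binary tree of states with root $C$ and size $2^{O(\ell)}$, such that:

- every leaf is trivial or local;
- every internal node has a split rule whose two moves come from its children.

The construction uses $2^{O(\ell)}$ path operations, list lookups and calls to the $(k-1)$-oracle.

*Proof.* Call $\mathrm{Expand}(C,0)$, where $\mathrm{Expand}(C,i)$ is defined for $C\subseteq W_i$ as follows.

If $C$ is trivial, stop. Otherwise, if $C\subseteq U_{i+1}$, call $\mathrm{Expand}(C,i+1)$. In this case $i+1<\ell$, because $U_\ell=\{s\}$.

In the remaining case, fix a member $a$ of $C$ outside $U_{i+1}$. Note that $a\in\Gamma^{(i)}(a)$. While $C$ is nontrivial and has a member $v\notin\Gamma^{(i)}(a)$, do the following.

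1. Put $B=C-a-v$. By Proposition 5, $T_B[a,v]$ has an internal vertex in $U_{i+1}$. Let $x$ be the first one. By the same proposition, $x\in\Gamma^{(i)}(a)$.
2. Apply the split rule at $x$. This gives $C$ the children $B+v+x$ and $B+a+x$, both contained in $W_i$.
3. Call $\mathrm{Expand}(B+v+x,i)$, and continue the loop with $C:=B+a+x$.

Each iteration decreases the number of members outside $\Gamma^{(i)}(a)$. So the loop ends after at most $k-1$ iterations, at a trivial or local state.

Each recursive call either increases $i$, or keeps $i$ and decreases the number of members outside $U_{i+1}$. The recursion therefore has depth at most $(k+1)\ell$ and branching at most $k-1$. ∎

### 4.3 Proof of Theorem 4

**Preprocessing.** Build a directed graph $X$ of states and moves. It contains every local state and one step rule for each nontrivial local state. For each state at which a move of one of these step rules starts, it also contains the tree of Lemma 13. Equal states are identified. The graph $X$ is built in time $NK^{O(1)}$.

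Every nontrivial state of $X$ is local or is an internal node of one of the trees. So it has a complete rule in $X$, and hence a tight incoming move. By Lemma 12, following tight moves backwards must end at a trivial state. Thus every state of $X$ is reachable from a trivial state by tight moves.

Give each trivial state $C$ of $X$ the initial label $\Phi(C)$, which is known. Run Dijkstra's algorithm on $X$ with the move lengths, which are nonnegative by Lemma 12. Every path to a state $C$ yields a label of at least $\Phi(C)$, and a path of tight moves yields exactly $\Phi(C)$. Hence the final labels equal $\Phi$, and all moves of the shortest-path forest are tight.

Solve all states of $X$ along this forest, and store the solved local states in a search tree. The total time is $NK^{O(1)}$.

**Queries.** Suppose we are asked for $P_A(v)$. If $|A|<k-1$, use the $(k-1)$-oracle. Otherwise build the tree of Lemma 13 for $A+v$. Its leaves are solved by lookup or by the $(k-1)$-oracle.

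At an internal node, the move with the smaller value of $\omega(C')+c(Z)$ is tight. This follows from (3), since at least one of the two moves is tight. We can therefore solve the tree from the leaves upwards.

The query times satisfy $Q_k\le2^{O(\ell)}(Q_{k-1}+\log^2N)$. As $k\le p$ is constant, $Q_k\le2^{O(\ell)}\log^2N$. ∎

## 5. Proof of Theorem 1

### 5.1 Making the instance normal

We use the isolation lemma of Mulmuley, Vazirani and Vazirani [11]. If the elements of an $r$-element set receive independent uniform weights from $\{1,\dots,D\}$, then any fixed nonempty family of subsets has a unique member of minimum weight with probability at least $1-r/D$. Take $D=m^\gamma$ for a sufficiently large constant $\gamma$.

Construct a graph $G'$ from $G$ in two steps.

1. Add $p$ parallel *dummy* arcs from $s$ to every other vertex.
2. Replace each vertex $v$ by a balanced binary tree with one leaf for each incident arc, and attach that arc to its leaf. Identify $v$ with the root. Replace each tree edge by $p$ parallel arcs in each direction.

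The graph $G'$ has $N=O(m)$ vertices and bounded degree. Its costs are quadruples, ordered lexicographically:

| Arc $e$ | Cost |
|---|---|
| original | $(0,\ c(e),\ w_1(e),\ w_2(e))$ |
| dummy | $(1,\ 0,\ 0,\ w_2(e))$ |
| tree | $(0,\ 0,\ 0,\ w_2(e))$ |

Here all the values $w_1(e)$ and $w_2(e)$ are independent and uniform in $\{1,\dots,D\}$.

All costs are positive. Every request in $G'$ is feasible, since its $i$-th path can use the $i$-th copies of the dummy and tree arcs.

There are only $m^{O(1)}$ requests. Apply the isolation lemma to the $c$-optimal flows in $G$, and then to the flows in $G'$ that are optimal in the first three coordinates. With high probability, both of the following hold:

- every feasible request $S$ in $G$ has a unique optimal flow $F_G(S)$ under the costs $(c,w_1)$;
- $G'$ is normal.

Let $S$ be a request in $G$. A solution in $G$ consisting of simple paths lifts to $G'$, with the $i$-th path using the $i$-th copies of the tree arcs. Conversely, contracting the trees turns an $S$-flow of $G'$ without dummy arcs into an $S$-flow of $G$. Both operations preserve $(c,w_1)$.

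Hence $S$ is feasible in $G$ exactly when the first coordinate of $\omega(S)$ is zero. In that case the second coordinate is its optimal cost, and the original arcs of $F(S)$ form $F_G(S)$.

### 5.2 Costs and paths

Apply Theorem 4 to $G'$ with $k=p$. Querying $t^i$ for all $t$ and all $i\le p$ gives part 1 of Theorem 1. The cost queries of part 3 are immediate.

To list a solution, note that $F(S)$ is acyclic, because costs are positive. From each member of $S$, walk backwards to $s$ along arcs of $F(S)$ not yet traversed. Flow conservation ensures that this is always possible. Each step takes $O(1)$ of the membership tests of Section 2.3, since degrees are bounded. The resulting paths are simple, so they use $O(\log m)$ tree arcs per original arc. This gives part 3.

### 5.3 The preserver

Let $H$ contain, for each $t\ne s$, the arcs of $F_G(t^{\sigma(t)})$ that enter $t$. It is computed with one membership test per arc of $G$. The flow $F_G(t^{\sigma(t)})$ is acyclic and has no sink other than $t$, so none of its arcs leaves $t$. Hence $t$ has in-degree exactly $\sigma(t)$ in $H$.

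We show that $H$ contains $f=F_G(S)$ for every feasible request $S$. This extends the existence theorem of [2] to arbitrary requests. As in [2], we consider the difference of two optimal flows.

No arc of $f$ enters $s$, because $f$ is acyclic and has no other source. Fix $t\ne s$ and put $g=F_G(t^{\sigma(t)})$. Let $J$ consist of the forward darts of the arcs in $f\setminus g$ and the backward darts of the arcs in $g\setminus f$. Then $J$ lies in the residual graph of $g$, and its reverse lies in the residual graph of $f$. A directed cycle of $J$ and its reverse would both have positive cost. So $J$ is acyclic.

Suppose some arc of $f\setminus g$ enters $t$. Follow $J$ backwards from $t$ until reaching a vertex with no entering dart. This vertex differs from $t$ and has positive net outflow in $J$.

The net outflow of $J$ is nonpositive outside $\{s,t\}$, and is at most $p-\sigma(t)$ at $s$. So the vertex reached is $s$, and $\sigma(t)<p$. But then we have found an augmenting $s$–$t$ path for $g$, contradicting the definition of $\sigma(t)$. Thus every arc of $f$ entering $t$ lies in $g$, and hence in $H$. This proves part 2.

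### 5.4 Choice of $K$

Taking $K=\lceil2^{\sqrt{\log_2N}}\rceil$ gives $\ell=O(\sqrt{\log N})$ and the main bounds of Theorem 1. Taking $K=\lceil N^\delta\rceil$, for a sufficiently small constant $\delta=\delta(p,\varepsilon)>0$, gives $\ell=O(1)$ and the alternative bounds. ∎
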